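\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Afu}{\mathbb A^1}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}\newcommand{\rd}{\mathrm d}
\newcommand{\coH}{\mathrm H}\newcommand{\EMHS}{\mathsf{EMHS}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
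\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ai}{Ai}\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Frobenius slopes of exponential motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exponential sums obtained by reducing modulo $p$ a fixed regular function on a smooth variety over $\QQ$. We assume that the function is proper or that its twisted cohomology lives in a single degree. For every large prime $p$, we express the Frobenius slopes, up to $O(1/p)$, in terms of the irregular Hodge filtration, of a diagram automorphism of the differential Galois group, and of the slopes of a part which is ulterior in the sense of Anderson. In particular, if the twisted Gauss--Manin connection is irreducible of rank greater than one, the Newton polygons converge to the irregular Hodge polygon along the primes which split in a number field. They converge along all primes if the group is special linear or symplectic.
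\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a regular function on a smooth quasi-projective variety $U$ over $\QQ$, and let $n$ be an integer. Two families of rational numbers are attached to these data. The \emph{Hodge exponents} are the jumps, counted with multiplicities, of the irregular Hodge filtration \cite{Del07,Sab10,Yu14,ESY17} on $\coH^n_{\mathrm{dR},c}(U,\rd+\rd f)$. The \emph{slopes} at a large prime $p$ are the $p$-adic valuations of the Frobenius eigenvalues on $\coH^n_c(U_{\Fb_p},\cL_{\psi(f)})$, where $\psi$ is a nontrivial additive character of $\FF_p$. Katz asked how the slopes vary with $p$ \cite[\S5.1]{Kat80}, and Deligne introduced his filtration in the hope that it would give information on them.

Most of what is known concerns nondegenerate Laurent polynomials. For these, Adolphson and Sperber \cite{AS89} proved that the Newton polygon lies above the Hodge polygon. Wan \cite{Wan04} conjectured that, under a condition on the polytope, the gap tends to zero with $1/p$ when the coefficients are generic. Zhu proved this for polynomials in one variable \cite{Zhu03,Zhu04}. Generic Newton polygons in several variables are treated in \cite{Bla11,Zhu12}, and Ren \cite{Ren26} recently obtained an error $O(1/p)$ for the generic slopes smaller than one, for every polytope. On curves of any genus the Hodge bound is due to Kramer-Miller \cite{KM21}.

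For an arbitrary fixed pair $(U,f)$ there is an obstruction to convergence. If $f=0$, the slopes are those of a classical motive, which may be non-ordinary at infinitely many primes. The same happens for the ulterior motives of Anderson \cite{And86}, which combine classical motives with Gauss sums. Sabbah and Yu \cite{SY23} describe the Hodge theory of these objects by means of finite monodromic exponential mixed Hodge structures, and compute the Hodge numbers of those attached to Airy moments. We show in this article that, apart from a diagram automorphism, such objects are the only obstruction.

The spaces $\coH^n_{\mathrm{dR},c}(U,\rd+u\,\rd f)$, for $u\neq0$, form a vector bundle with connection $H$ on $\Gm$. We write its semisimplification over $\Qb$ as
\[
H^{\mathrm{ss}}=P_1^{d_1}\oplus\dots\oplus P_m^{d_m},
\]
with the $P_i$ irreducible and pairwise non-isomorphic. Let $G$ be the differential Galois group of $H^{\mathrm{ss}}$ and $G'$ the derived group of its identity component. The irregular Hodge filtration determines a dominant rational cocharacter $\mu$ of $G'$ (Section \ref{subsec:mu}), and the Hodge exponents take the form
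\[
\langle\chi,\mu\rangle+h_{ij}\qquad(1\leq i\leq m,\ 1\leq j\leq d_i),
\]
where $\chi$ runs through the weights of $G'$ on $P_i$, with multiplicities. For an automorphism $\gamma$ of the Dynkin diagram of $G'$, we denote by $\mu_\gamma$ the average of the $\gamma$-orbit of $\mu$.

\begin{thm}\label{thm:main}
Assume that $f$ is proper, or that $\coH^q_{\mathrm{dR},c}(U,\rd+\rd f)=0$ for $q\neq n$. There exist a constant $C$ and a number field $L$ with the following property. For every prime $p>C$, there are a diagram automorphism $\gamma=\gamma_p$ preserving the isomorphism class of the representation $H^{\mathrm{ss}}$ of $G'$, and rational numbers $s_{ij}(p)$, such that the slopes at $p$, suitably ordered, differ by at most $C/p$ from the numbers
\[
\langle\chi,\mu_\gamma\rangle+s_{ij}(p).
\]
Moreover:
\begin{itemize}
\item if $p$ splits completely in $L$, then $\gamma_p=1$;
\item if $p$ splits completely in $L$ or if $m=1$, then $\sum_js_{ij}(p)=\sum_jh_{ij}$ whenever $\rk P_i>1$.
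\end{itemize}
\end{thm}

\begin{cor}\label{cor:ordinary}
Under the same assumption, the slopes at $p$ differ from the Hodge exponents by at most $C/p$ in each of the following cases:
\begin{enumerate}
\item $d_i=1$ and $\rk P_i>1$ for all $i$, and $p>C$ splits completely in $L$;
\item $H$ is irreducible of rank $r>1$, no nontrivial diagram automorphism fixes its highest weight, and $p>C$ is arbitrary.
\end{enumerate}
Case \textup{(2)} includes $G'=\mathrm{SL}_r$, $G'=\mathrm{Sp}_r$, and $G'=\mathrm{SO}_r$ with $r$ odd.
\end{cor}

No toric structure, nondegeneracy or genericity is assumed, and $U$ may have non-ordinary reduction. For instance, case (1) applies to a finite map from a curve of any genus to $\Afu$ with doubly transitive geometric monodromy group, as soon as $\rk H>1$. The error term cannot be improved: the smallest slope of $x^3+x$ is $\frac13+\frac2{3(p-1)}$ for large $p\equiv2\bmod3$. The average $\mu_\gamma$ is the analogue of the $\mu$-ordinary Newton point (cf.\ \cite{RR96}). Periodic behaviour of this kind was observed for special polynomials in \cite{BFZ08,OY16}.

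We do not determine the individual numbers $s_{ij}(p)$; for $f=0$ this is the problem of the slopes of a classical motive. They are governed by the action of Frobenius on the $G'$-invariant tensors. The constituents of these invariants have rank one, so they are finite monodromic up to adding a constant to the function. It is in this sense that the remaining part is ulterior. Proposition \ref{prop:classical} gives a precise reduction to the classical ordinarity problem.

The Airy moments of \cite{SY23} are entirely ulterior. After any additive twist, however, the Hodge numbers found there describe the slopes at all large primes. Let $\mathcal Ai$ be the sheaf on $\Afu_z$ with stalks $\coH^1_c(\Afu_{\Fb_p},\cL_{\psi(x^3/3-zx)})$.

\begin{cor}\label{cor:Airy}
Let $k\geq3$ be odd. There exists $C$ such that, for all $p>C$ and all $a\in\FF_p^\times$, the slopes of $\coH^1_c(\Afu_{\Fb_p},\Sym^k\mathcal Ai\otimes\cL_{\psi(az)})$ differ by at most $C/p$ from the numbers $(k+2i)/3$, $1\leq i\leq(k+1)/2$.
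\end{cor}

\subsubsection*{Organization of the paper}
Section \ref{sec:Hodge} contains the Hodge-theoretic preliminaries. In Section \ref{sec:Frob} we use Dwork's method to write down the Frobenius structure on the Laplace transform of the Gauss--Manin connection of a smooth projective family. Section \ref{sec:estimates} contains the two main estimates. The first is an asymptotic analogue of Mazur's theorem: the elementary divisors of Frobenius are given by the Hodge exponents. The second says that, on an irreducible connection, there is almost no cancellation in the trace of Frobenius. In Section \ref{sec:Newton} we apply them to highest weight representations, which determines the $G'$-component of the Newton cocharacter. The results stated above are deduced in Section \ref{sec:proof}, the only place where the assumption on $(U,f)$ is used.

\section{Exponential mixed Hodge structures and their connections}\label{sec:Hodge}

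\subsection{A review of the irregular Hodge filtration}
Let $\EMHS$ be the category of exponential mixed Hodge structures of Kontsevich and Soibelman \cite{KS11}; we follow \cite[\S4]{SY23}. Let $\theta$ be the coordinate on $\Afu$ and $\partial=\partial_\theta$. To a regular holonomic module $N$ on $\Afu$ we attach its localized Laplace transform
\[
H(N)=N[u,u^{-1}]/(\partial+u)N[u,u^{-1}],\qquad\nabla_u[x]=[\theta x]\quad(x\in N).
\]
We use the following facts.
\begin{itemize}
\item[(H1)] $H(N)$ is a vector bundle with connection on $\Gm$, regular at $0$ and with slopes $\leq1$ at infinity. This construction defines an exact tensor functor on $\EMHS$. It kills the constant modules, and it sends the other simple modules to pairwise non-isomorphic irreducible connections. The trivial connection comes from the Dirac module $\delta_0$.
\item[(H2)] If $N$ underlies a mixed Hodge module, the irregular Hodge filtrations of the fibres form a decreasing filtration $F^\alpha H(N)$ by subbundles, with rational jumps. It is defined over $\QQ$ if $(N,F)$ is. Morphisms are strict on each fibre, and the filtration is compatible with tensor products (\cite[\S\S1, 6]{Sab10}, \cite{SY15}, \cite[Th.\,3.39]{Sab18}, \cite[\S4.2]{SY23}).
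\item[(H3)] For a finite monodromic object, the Hodge exponents are integers on the part with trivial monodromy and are not integers on its complement \cite[\S5.3]{SY23}.
\end{itemize}

\subsection{The Hodge cocharacter}\label{subsec:mu}
Let $M$ be a direct sum of pure objects of $\EMHS$. Its connection $H$ is semisimple, say $H=\bigoplus P_i\otimes M_i$. Fix $u_0\in\CC^\times$, and let $G\subset\GL(H_{u_0})$ be the differential Galois group, which is reductive. We denote by $G'$ the derived group of $G^0$, by $\fg$ its Lie algebra, by $Z=\prod\GL(M_i)$ the centralizer of $G$, and by $\cN$ the normalizer of $G\cdot\Gm$.

\begin{lemma}\label{lem:groups}
We have $G\subset\cN^0=G'Z$, and the filtration of $H_{u_0}$ is split by a rational cocharacter $\tilde\mu$ of $\cN^0$.
\end{lemma}

\begin{proof}
The $G$-invariants in a tensor construction on $H_{u_0}$ form the fibre of a subobject, namely the summand supported at $\theta=0$. As $G$ is the fixer of its invariants, the Tannaka group of $M$ normalizes $G$. By (H2) and \cite[IV.2]{Saa72}, the filtration is split by a rational cocharacter $\tilde\mu$ of this group. This proves the last assertion.

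Complete reducibility of the $G$-module $\End(H_{u_0})$ gives $\cN^0=G^0Z$. Let $\eta\in\cN^0$ act as $\exp(2\pi\mathrm i\alpha)$ on the weight $\alpha$ subspace of $\tilde\mu$. By (H3), $\eta$ fixes all $G$-invariant tensors, so $\eta\in G$. The group $G/G^0$ is cyclic and its characters correspond to Kummer connections. Each of them occurs in a tensor construction, so by (H3) the nontrivial ones are nontrivial on $\eta$. Hence $\eta$ generates $G/G^0$, and $G\subset G^0Z$. It follows that the centre of $G^0$ lies in $Z$, so that $G^0Z=G'Z$.
\end{proof}

In particular each $P_i$ is irreducible under $G'$. A rational cocharacter of $\cN^0$ is in a unique way the sum of one of $G'$ and one of $Z$. We let $\mu$ be the dominant conjugate of the $G'$-component of $\tilde\mu$, and we let $h_{ij}$ be the weights of the $Z$-component on $M_i$.

The subspace $\fg\subset\End(H_{u_0})$ and its orthogonal for the trace form are $\cN$-stable, and $Z$ acts trivially on $\fg$. Applying the lemma to all fibres, we see that a decomposition of the $G'$-module $\fg^{\otimes j}$ is a decomposition of filtered connections. The largest Hodge exponent of a summand of highest weight $\chi$ is $\langle\chi,\mu\rangle$. Thus $\mu$ does not depend on $u_0$. By considering a direct sum $M\oplus M'$, one also sees that the action of $\mu$ on $P_i$ depends only on the connection $P_i$.

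\subsection{The connection attached to a smooth projective family}\label{subsec:family}
Let $S\subset\Afu_\QQ$ be a nonempty finite closed set with monic reduced equation $\Delta$, let $j:B\hookrightarrow\Afu$ be its complement, and let $g:Y\to B$ be smooth and projective. We set $V=\Gamma(B,R^wg_*\Omega^\bullet_{Y/B})$, with its Gauss--Manin derivation $\partial$ and its Hodge filtration, so that $F^0V=V$ and $F^{w+1}V=0$.

The singularities are regular with rational exponents. A section $x\in V$ thus has a rational order at each $s\in S$ and a rational degree $\deg x$ at infinity. They measure its growth in a flat frame, up to logarithms. Let $\Lambda\subset V$ be the $\QQ[\theta]$-lattice of sections of order $\geq-1$ at all points of $S$, and put $F^i\Lambda=F^iV\cap\Lambda$. By the Birkhoff--Grothendieck theorem with a flag at infinity, we can fix a basis $(b_i)$ of $\Lambda$ such that
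\begin{equation}\label{eq:reduced}
\deg\textstyle\sum a_ib_i=\max(\deg a_i+\deg b_i).
\end{equation}

The module $V=\sum_j\partial^j\Lambda$ underlies the mixed Hodge module $N=j_*V$, whose Hodge filtration is
\[
F^kN=\textstyle\sum_{j\geq0}\partial^jF^{k+j}\Lambda.
\]
We write $H_*(V)=H(N)$. Its Hodge exponents are nonnegative, since they occur in $\coH^{w+1}_{\mathrm{dR}}(Y,\rd+\rd g)$. The minimal extension of $V$ is pure of weight $w+1$ and defines a subconnection $H(V)\subset H_*(V)$. A class belongs to $H(V)$ if and only if it vanishes in the cokernel of $\partial+u$ on the punctured formal disc at each $s\in S$. By duality and (H2), the Hodge exponents of $H(V)$ are symmetric about $(w+1)/2$.

\begin{lemma}\label{lem:growth}
Let $k\in\ZZ$ and $\beta\geq0$. If $x\in F^kN$ and $\deg(\theta x)\leq\beta$, then $[x]\in F^{k+1-\beta}H_*(V)$.
\end{lemma}

\begin{proof}
For $\beta<1$, the form $x\,\rd\theta=(\theta x)\,\rd\theta/\theta$ is by definition a global section of the step $k+1-\beta$ of the Deligne filtration of the twisted de Rham complex \cite[\S6]{Sab10}. For $\beta\geq1$ we use induction, since $[x]=-u^{-1}[\partial x]$, with $\partial x\in F^{k-1}N$ and $\deg(\theta\partial x)\leq\beta-1$.
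\end{proof}

\section{The Frobenius structure}\label{sec:Frob}

We keep the setting of Section \ref{subsec:family}.

\begin{notation}\label{nota}
An object is \emph{fixed} if it does not depend on $p$. The letter $C$ denotes fixed positive constants, and $p$ is large with respect to all fixed data. We fix a prime $\ell$ and identify $\Qb_\ell$ and $\Qb_p$ with $\CC$. The valuation $v$ satisfies $v(p)=1$; on functions and matrices it denotes the Gauss valuation, unless another domain is specified. Let $K_0$ be a finite unramified extension of $\QQ_p$ containing the finitely many algebraic numbers which occur in the fixed data, and let $\cO$ be its ring of integers. Let $\pi$ be the root of $\pi^{p-1}=-p$ for which the Dwork isocrystal $\rd+\pi\,\rd\theta$ corresponds to $\psi$. Dwork's splitting function satisfies
\[
E(t)=\exp\pi(t-t^p)=\sum_{n\geq0}\lambda_nt^n,\qquad\lambda_n\in\pi^n\QQ_p,\qquad v(\lambda_n)\geq n(p-1)/p^2.
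\]
We often use that a fixed Laurent polynomial in $u$ has Gauss valuation $\geq-C/p$ after the substitution $u=\pi t$ or $u=\pi t^p$. No constant depends on $\psi$.
\end{notation}

\subsection{The Cartier operator}
Let $V^\dagger$ be the module of overconvergent sections of $V$ on $\{|\theta|\leq1,\ |\Delta|=1\}$. Let $\Lambda_\cO$ be the $\cO[\theta]$-span of the $b_i$, and put $\Lambda_s=\Lambda_\cO\otimes\cO[[\theta-s]]$ for $s\in S$. We use three classical results.
\begin{itemize}
\item[(F1)] $V^\dagger$ is an overconvergent $F$-isocrystal whose fibres are the crystalline cohomology groups of the fibres of $g$ (\cite[Th.\,5]{Ber86}, \cite[\S4]{Tsu03}). Each Frobenius lift $\sigma$ gives a horizontal isomorphism $\Phi_\sigma:\sigma^*V^\dagger\to V^\dagger$, and different lifts are related by Taylor's formula.
\item[(F2)] On the $p$-adic completion of $B$, the map $\Phi_\sigma^{-1}$ sends the de Rham lattice into $\sum_ip^{-i}\sigma^*F^i$, where $F^i$ is the Hodge filtration of the lattice. This is Mazur's theorem \cite{Maz73}, applied at the Teichm\"uller points.
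\item[(F3)] On the open residue disc of a point of $S\cup\{\infty\}$, with coordinate $z$, the connection $V$ is isomorphic to $\rd+A\,\rd z/z$, with $A$ constant and with rational eigenvalues. The isomorphism is meromorphic at $z=0$ and analytic elsewhere. This is Christol's transfer theorem \cite{Chr84}, which applies by (F1).
\end{itemize}

Since $V$ is defined over $\QQ$, we may take all lifts to be $\cO$-linear. We define $\kappa_\sigma:V^\dagger\to V^\dagger$ by
\[
\kappa_\sigma(x)\,\rd\theta=p^{-1}\Tr_\sigma\bigl(\Phi_\sigma^{-1}(x)\,\rd\theta\bigr).
\]
This is a left inverse of Frobenius on one-forms. From now on $\sigma(\theta)=\theta^p$ and $\kappa=\kappa_\sigma$, so that
\begin{equation}\label{eq:kappa}
\kappa(\theta^px)=\theta\kappa(x),\qquad\kappa(\partial x)=\partial\kappa(p\theta^{p-1}x).
\end{equation}
The change of lift in the next proof is the device used for pole order estimates in \cite{KT12}.

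\begin{lemma}\label{lem:Cartier}
Let $b\in\Lambda_\cO$ and $x=\kappa(b)$.
\begin{enumerate}
\item The section $x$ extends to the residue disc at infinity, with at most a pole at its centre, and $\deg(\theta x)\leq\deg(\theta b)/p$.
\item At each $s\in S$ we have $x=\sum_{j\geq0}(p^j/j!)\,\partial^jy_j$, with $y_j\in\sum_{i=0}^wp^{-i-1}F^i\Lambda_s$.
\end{enumerate}
In particular, the coordinates of $x$ are analytic on $\{v(\Delta)\leq1/2\}\subset\Afu$, and have valuation $\geq-w-1$ on the part of this set where $v(\theta)\geq0$.
\end{lemma}

\begin{proof}
On an annulus, a horizontal map between two connections of the form $\rd+A\,\rd z/z$ is given by Laurent polynomials and respects orders. Pullback by $z\mapsto z^p$ multiplies orders by $p$, and the trace sends $z^a\rd z/z$ to $z^{a/p}\rd z/z$ or to zero. By (F3), for a lift of this form the Cartier operator preserves meromorphy on the disc. It also sends forms of order $\geq a$ with respect to $\rd z/z$ to forms of order $\geq a/p$. For $z=1/\theta$ this gives (1).

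Let $s_0\in S$ satisfy $s_0^p\equiv s\bmod p$, and consider the lift $\sigma_s(\theta)=s+(\theta-s_0)^p$. By the preceding argument, $\kappa_{\sigma_s}$ sends $\Lambda_\cO$ to sections of $\Lambda$ which are analytic on the whole residue disc of $s$. In a basis adapted to $F^\bullet\Lambda$, (F2) and the maximum principle give
\[
\kappa_{\sigma_s}(\Lambda_\cO)\subset\textstyle\sum_ip^{-i-1}F^i\Lambda_s.
\]
Write $\sigma_s(\theta)-\sigma(\theta)=ph$ with $h\in\cO[\theta]$. Taylor's formula for the dual of $V$, transposed by the residue pairing, reads
\[
\kappa(b)=\sum_{j\geq0}\frac{p^j}{j!}\,\partial^j\kappa_{\sigma_s}(h^jb).
\]
This proves (2). The last assertion follows from $\partial^j\Lambda_s\subset(\theta-s)^{-j}\Lambda_s$ and $v(p^j/j!)\geq j/2$.
\end{proof}

\subsection{The Dwork operator}
Let $W$ be the affinoid $\{v(\theta)\geq-1/2,\ v(\Delta)\leq1/4\}$. We equip the space $V(W)$ with the supremum norm in the basis $(b_i)$, and we fix a basis of $H_*(V)$ over $\QQ[u,u^{-1}]$.

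\begin{lemma}\label{lem:class}
There is a fixed $\epsilon\in(0,1/8]$ such that $x\mapsto[x]$ extends to a map of norm $\leq p^C$ from $V(W)$ to the analytic sections of $H_*(V)$ on the annulus $|v(u)|\leq\epsilon$. It satisfies $[\partial x]=-u[x]$ and $[\theta x]=\nabla_u[x]$.
\end{lemma}

\begin{proof}
By the Mittag-Leffler decomposition it is enough to bound the classes of $\theta^ab_i$ and $(\theta-s)^{-a}b_i$, whose valuations on $W$ are $-a/2$ and $-a/4$. The coordinates of $[\theta^ab_i]=\nabla_u^a[b_i]$ are Laurent polynomials over $\cO$ with exponents bounded in absolute value by $C(a+1)$. This settles the first case if $\epsilon$ is small.

For $a\geq1$, the map $\Delta^{1-a}\Lambda_\cO/\Delta^{2-a}\Lambda_\cO\to\Delta^{-a}\Lambda_\cO/\Delta^{1-a}\Lambda_\cO$ induced by $\partial$ has determinant $\delta_a=\prod(\rho+1-a)$, up to a unit. Here $\rho\in[-1,0)$ runs through the exponents of $\Lambda$ along $S$. Any $x\in\Delta^{-a}\Lambda_\cO$ can thus be written $\partial x'+x''$, where $x',x''\in\delta_a^{-1}\Delta^{1-a}\Lambda_\cO$ have degree at most $\max(\deg x,C)$. As $[x]=[x'']-u[x']$, induction shows that the class of $(\theta-s)^{-a}b_i$ has valuation at least $-v(\delta_1\cdots\delta_a)-\epsilon a-C$ on the annulus. The exponents being fixed rational numbers, we have
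\[
v(\delta_1\cdots\delta_a)\leq C\bigl(a/(p-1)+\log_p(Ca)\bigr)\leq a/8+C
\]
for $p$ large. This gives the bound, and the two identities follow by continuity.
\end{proof}

For a fixed $b\in\Lambda$ we set
\begin{equation}\label{eq:Psi}
\Psi(t)[b]=\bigl[\kappa(E(t\theta)b)\bigr]_{u=\pi t^p}=\sum_{n\geq0}\lambda_nt^n\bigl[\kappa(\theta^nb)\bigr]_{u=\pi t^p}.
\end{equation}
By Lemma \ref{lem:Cartier}, $\kappa(\theta^nb)$ has valuation $\geq-n/(2p)-C$ on $W$. By Lemma \ref{lem:class}, on the annulus $|v(t)|\leq\epsilon/(2p)$,
\begin{equation}\label{eq:tail}
\text{the $n$-th term of \eqref{eq:Psi} has valuation }\geq n/(4p)-C.
\end{equation}
Writing $E=E(t\theta)$, we deduce from \eqref{eq:kappa} that, for $x\in V$,
\begin{align*}
\kappa\bigl(E\cdot(\partial+\pi t)x\bigr)&=(\partial+\pi t^p)\,\kappa(p\theta^{p-1}Ex),\\
\kappa(E\cdot\pi\theta x)&=(\partial_t+p\pi t^{p-1}\theta)\,\kappa(Ex).
\end{align*}
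Since $V=\sum\partial^j\Lambda$, the first identity shows that \eqref{eq:Psi} makes sense for all elements of $V$ and defines a linear map $\Psi(t):H_*(V)_{\pi t}\to H_*(V)_{\pi t^p}$. The second one shows that $\Psi$ is horizontal. In other words, if $A(u)$ is the matrix of $u\nabla_u$, then
\begin{equation}\label{eq:ODE}
t\,\frac{\rd\Psi}{\rd t}=\Psi A(\pi t)-pA(\pi t^p)\Psi.
\end{equation}

\subsection{Comparison with the $\ell$-adic realization}
Let $\cV=R^wg_*\Qb_\ell$. For large $p$ its reduction is tame. The Fourier transform of $j_*\cV$ therefore restricts on $\Gm{}_{,\FF_p}$ to a lisse sheaf $\cF(V)$, with stalks $\coH^1_c(\Afu_{\Fb_p},j_*\cV\otimes\cL_{\psi(t\theta)})$, which is pure of weight $w+1$ \cite{Del80,Lau87}. For a connection $T$ on $\Gm$, we denote by $T^\dagger$ its pullback by $u=\pi t$ to the overconvergent functions on $|t|=1$. Recall that a lisse sheaf and an overconvergent $F$-isocrystal are \emph{companions} if their characteristic polynomials of Frobenius agree at all closed points.

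\begin{prop}\label{prop:companion}
The map $\Psi$ preserves $H(V)$, and $(H(V)^\dagger,\Psi^{-1})$ is a companion of $\cF(V)$. If $r=\rk H(V)$, there are fixed $a,c\in\QQ$ such that
\begin{equation}\label{eq:det}
\det\bigl(\Psi|H(V)\bigr)=c_p\,t^{(1-p)a}E(t)^c,\qquad v(c_p)=-r(w+1)/2.
\end{equation}
\end{prop}

\begin{proof}
Let $t\neq0$ be a Teichm\"uller point. We claim that $\partial+\pi t$ is bijective on $V^\dagger/V$. This quotient is the sum, over the discs in (F3), of the sections over the Robba ring modulo those which are meromorphic on the disc with a pole at the centre only. At a finite point, multiplication by the unit $\exp(\pi tz)$ and d\'evissage reduce the claim to the bijectivity of $z\partial_z+\rho$, with $\rho\in\QQ$, on overconvergent series in $1/z$ modulo polynomials. This is clear. At infinity, (F3) shows that $\sum_j(-\partial)^j(\pi t)^{-j-1}$ converges on each circle $|\theta|>1$. It inverts $\partial+\pi t$ over the Robba ring and preserves meromorphy. The claim follows.

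Thus $H_*(V)_{\pi t}$ is the first rigid cohomology of $B$ with coefficients in the twist of $V^\dagger$ by $\rd+\pi t\,\rd\theta$. The rigid class map is continuous, its target being finite dimensional, so it agrees with that of Lemma \ref{lem:class}. Hence $\Psi(t)$ is the inverse of Frobenius.

The same local computations identify $H(V)_{\pi t}$ with the kernel of restriction to the Robba rings. This parabolic cohomology is the weight $w+1$ quotient of the rigid $\coH^1_c$, whose other weights are smaller (\cite[\S\S9--10]{Cre98}, \cite{Ked06}). The stalk of $\cF(V)$ has the same description in $\ell$-adic cohomology \cite{Del80}. In both theories $\coH^0_c=\coH^2_c=0$, so the trace formulas show that the characteristic polynomials agree. Moreover $\Psi$ preserves $H(V)$ at all Teichm\"uller points, hence identically.

By (H1), the trace of $A(u)$ on $H(V)$ has the form $a+cu$, and \eqref{eq:ODE} gives the shape of the determinant. In particular $\Psi$ is invertible. At $t=1$, the determinant $\delta$ of Frobenius belongs to $\QQ(\zeta_p)$ and satisfies $\delta\bar\delta=p^{r(w+1)}$. There is only one prime above $p$ in this field, so $v(\delta)=r(w+1)/2$.
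\end{proof}

\section{Frobenius and the irregular Hodge filtration}\label{sec:estimates}

\subsection{Elementary divisors}
Let $T$ be a fixed connection on $\Gm{}_{,\Qb}$, equipped with a filtration by subbundles indexed by $\QQ$. Fix an adapted basis $(e_i)$, with exponents $\alpha_i$. Suppose given, for all large $p$, an invertible solution $\Psi=\sum_{n\in\ZZ}\Psi_nt^n$ of \eqref{eq:ODE}.

\begin{defi}\label{def:controlled}
We say that $(T,\Psi)$ is \emph{controlled} if
\begin{enumerate}
\item $\Psi_n$ has entries in $\pi^nK_0$;
\item $\Psi$ and $\Psi^{-1}$ are analytic, with valuation $\geq-C$, on the annulus $|v(t)|\leq1/(Cp)$;
\item $\Xi=\diag(p^{\alpha_i})\Psi$ satisfies $v(\Xi)\geq-C/p$ and $v(\Xi^{-1})\geq-C/p$.
\end{enumerate}
\end{defi}

These conditions do not depend on the fixed adapted basis. They are preserved by direct sums, tensor products and duals, and by passing to a $\Psi$-stable direct summand of filtered connections.

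\begin{thm}\label{thm:Mazur}
The connection $H(V)$, equipped with $\Psi$, is controlled.
\end{thm}

\begin{proof}
Condition (1) follows from \eqref{eq:Psi}, because $\pi t^p=-(\pi t)^p/p$. Condition (2) follows from \eqref{eq:tail} and \eqref{eq:det}, since $|E(t)-1|<1$ on the annulus. The Hodge exponents add up to $r(w+1)/2$, so $\det\Xi$ is a unit of valuation zero. It is thus enough to prove $v(\Xi)\geq-C/p$, and by strictness we may do so on $H_*(V)$.

Let $e^*$ be a coordinate function of a fixed adapted basis of $H_*(V)$, with exponent $\alpha\geq0$. It vanishes on $F^{>\alpha}$. As the $[b]$, $b\in\Lambda$, generate $H_*(V)$, we have to show that, for fixed $b$ and all $n$,
\begin{equation}\label{eq:goal}
v(\lambda_n)+v(e^*[x])\geq-\alpha-C/p,\qquad x=\kappa(\theta^nb),
\end{equation}
where classes are evaluated at $u=\pi t^p$. By \eqref{eq:tail} we may assume $n\leq Cp$. Put
\[
\beta=\bigl(n+\max(0,\deg\theta b)\bigr)/p,\qquad k=\lfloor\alpha+\beta\rfloor\geq0.
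\]
Then $\beta$ is bounded, $\deg(\theta x)\leq\beta$, and $v(\lambda_n)\geq\beta-C/p$. It suffices to prove $v(e^*[x])\geq-k-C/p$.

\emph{Step 1: algebraic approximation.} Fix a large integer $J$. Let $x_0$ be obtained by taking the polynomial parts of the coordinates of $\Delta^Jx$ and dividing by $\Delta^J$. By \eqref{eq:reduced}, $x_0$ belongs to $\Gamma\otimes K_0$, where
\[
\Gamma=\{y\in\Delta^{-J}\Lambda\mid\deg(\theta y)\leq\beta\}.
\]
By Lemma \ref{lem:Cartier}, the principal parts of $\Delta^Jx$ along $S$ have valuation $\geq J/2-w-1$ on $\{v(\Delta)\leq1/2\}$. So $x-x_0$ has valuation $\geq J/4-w-1$ on $W$. By Lemma \ref{lem:class} we can choose $J\geq4w+4$ in such a way that $v(e^*[x-x_0])\geq0$.

\emph{Step 2: local divisibility.} We claim that, at each $s\in S$,
\begin{equation}\label{eq:local}
x_0\in F^kN\otimes\cO[[\theta-s]][1/p]+p^{-k}\Delta^{-J}\Lambda_s.
\end{equation}
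Let $x_1$ be the sum of the terms with $j\leq J$ in Lemma \ref{lem:Cartier}(2). As $p>J$, it lies in the sum of the $p^{j-i-1}\partial^jF^i\Lambda_s$. Such a term is contained in the first summand of \eqref{eq:local} if $i-j\geq k$, and in the second one otherwise. Both $x-x_0$ and $x-x_1$ have nonnegative Gauss valuation, and $x_0-x_1$ has a pole of order at most $J$ with respect to $\Lambda_s$. Hence $x_0-x_1\in\Delta^{-J}\Lambda_s$, which proves the claim.

\emph{Step 3: global divisibility.} Put $\Gamma^k=\Gamma\cap F^kN$ and $Q=\Delta^{-J}\Lambda/F^kN$. The finitely generated $\QQ[\theta]$-module $Q$ has no torsion away from the nonempty set $S$. The finite dimensional space $\Gamma/\Gamma^k$ therefore injects into $Q/\Delta^{J'}Q$ for some $J'$. Only finitely many pairs $(\Gamma,k)$ occur. For large $p$, these injections of $\QQ$-vector spaces thus induce split injections of their $\cO$-lattices. From \eqref{eq:local} we obtain
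\[
x_0\in\Gamma^k\otimes K_0+p^{-k}\Gamma_\cO.
\]
Since $k+1-\beta>\alpha$, Lemma \ref{lem:growth} shows that $e^*$ kills the classes of $\Gamma^k$. On a fixed basis of $\Gamma$ it takes values of valuation $\geq-C/p$. Hence $v(e^*[x_0])\geq-k-C/p$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{The trace of Frobenius on an irreducible connection}
By the slopes of $(T,\Psi)$ we mean the valuations of the eigenvalues of $\Psi(1)^{-1}$. In the next proposition, irreducibility replaces the explicit nonvanishing computations of \cite{Zhu03,Ren26}. It plays a role similar to the one it has in zero estimates for $E$-functions.

\begin{prop}\label{prop:trace}
Let $(P,\Psi)$ be controlled, with $P$ irreducible over $\Qb$. Then its largest slope differs from its largest exponent by at most $C/p$.
\end{prop}

\begin{proof}
Put $a=v(\Psi)$. Condition (3) gives $a=-\max\alpha_i+O(1/p)$. All eigenvalues of $\Psi(1)$ have valuation $\geq a$, and one of them has valuation $\leq v(\tr\Psi(1))$. So we must prove that $v(\tr\Psi(1))\leq a+C/p$.

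For $l\in\ZZ$, let
\[
\tau_l=\sum_{k\in\ZZ}\tr\Psi_{l+k(p-1)}\in\pi^lK_0.
\]
We have $\tr\Psi(1)=\tau_0+\dots+\tau_{p-2}$. Since $K_0$ is unramified, the nonzero terms have distinct valuations. It is therefore enough to find one $l$ with $v(\tau_l)\leq a+C/p$.

By condition (2) there is a fixed integer $C_1$ such that $v(\Psi_n)\geq a+1$ for $|n|\geq C_1p$. Let $\mathcal P$ be the direct sum of copies of $P$ indexed by the pairs $(i,k)$ with $1\leq i\leq\rk P$ and $|k|\leq6C_1$. It is a fixed module over $\mathcal D=\Qb[u,u^{-1}]\langle u\partial_u\rangle$, and $\mathcal D$ acts on Laurent series in $t$ through $u=\pi t$. We define a $\Qb[u,u^{-1}]$-linear map $y$ from $\mathcal P$ to Laurent series: on the summand $(i,k)$, it is $(\pi t^p)^{-k}$ times the $i$-th row of $\Psi$. Both the last term of \eqref{eq:ODE} and the derivative of $t^{-kp}$ carry a factor $p$. By induction on the order of $Q$, it follows that
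\begin{equation}\label{eq:almost}
v\bigl(Q\,y(x)-y(Qx)\bigr)\geq a+1-C/p\qquad\text{for fixed }Q\in\mathcal D,\ x\in\mathcal P.
\end{equation}

Take $x=(u^ke_i)_{i,k}$. Then
\[
y(x)=\sum_{|k|\leq6C_1}t^{-k(p-1)}\tr\Psi(t).
\]
For $|l|\leq2C_1p$, the coefficient of $t^l$ in $y(x)$ differs from $\tau_l$ by a number of valuation $\geq a+1$.

The $\mathcal D$-module $P$ is simple, with endomorphism ring $\Qb$, and the elements $u^ke_i$ are linearly independent over $\Qb$. By Jacobson's density theorem, $x$ generates $\mathcal P$. We can thus fix operators $Q_{ij}\in\mathcal D$ such that $Q_{ij}x$ is the vector $e_j$ of the summand $(i,0)$. Then $y(Q_{ij}x)$ is the entry $(i,j)$ of $\Psi$.

Choose $i,j,n$ such that the entry $(i,j)$ of $\Psi_n$ has valuation $a$; in particular $|n|<C_1p$. By \eqref{eq:almost}, the coefficient of $t^n$ in $Q_{ij}\,y(x)$ has valuation $a$. It is a linear combination of the coefficients of $t^l$ in $y(x)$ with $|l-n|\leq C$, with scalars of valuation $\geq-C/p$. One of these coefficients has therefore valuation $\leq a+C/p$, and so does the corresponding $\tau_l$.
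\end{proof}

\section{The Newton cocharacter}\label{sec:Newton}

In this section $V$ is a finite direct sum of modules as in Section \ref{subsec:family}, possibly of different weights. We put $H=H(V)$ and $\cF=\cF(V)$.

\subsection{Horizontal tensors}

\begin{prop}\label{prop:tensors}
Fix $j\geq1$ and let $T=\End(H)^{\otimes j}$. There is an $\ell$-adic representation $R_j$ of $\mathrm{Gal}(\Qb/\QQ)$ such that, for large $p$, all horizontal sections of $T^\dagger$ are algebraic, and Frobenius has the same eigenvalues on them as on $R_j$.
\end{prop}

\begin{proof}
Consider the perverse sheaf $j_*\cV[1]$ on $\Afu_\QQ$ and the pullback of its dual by $\theta\mapsto-\theta$. Take the additive convolution of $j$ copies of each, and let $\cK$ be its perverse cohomology in degree zero. Over $\Gm$, the Fourier transform of $\cK$ is $\End(\cF)^{\otimes j}[1]$ in characteristic $p$, and its de Rham counterpart is $T$.

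Choose a Jordan--H\"older series of $\cK$ over $\QQ$, and let $R_j$ be the sum of the factors supported at the origin. The other factors are supported at other points or are middle extensions. For large $p$ this description survives reduction modulo $p$, by generic base change and tameness. Only $\delta_0$ has a nonzero constant Fourier transform among simple objects. Now $T$ is semisimple, and $\End(\cF)^{\otimes j}$ is geometrically semisimple by purity. Hence $\dim\coH^0_{\mathrm{dR}}(\Gm,T)=\dim R_j$, and the geometric invariants of $\End(\cF)^{\otimes j}$ have the Frobenius eigenvalues of $R_j$.

By Proposition \ref{prop:companion}, $T^\dagger$ and $\End(\cF)^{\otimes j}$ are direct sums of pure companions. For a pure object of weight $\omega$ on $\Gm$, in either theory, $\coH^2_c$ has weight $\omega+2$ and $\coH^1_c$ has smaller weights \cite{Del80,Ked06}. So the $L$-function determines the eigenvalues on $\coH^2_c$ and, by duality, on $\coH^0$. Thus $\coH^0(T^\dagger)$ has the eigenvalues of $R_j$. In particular it has the same dimension as its subspace of algebraic sections.
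\end{proof}

Pure overconvergent $F$-isocrystals are geometrically semisimple \cite[\S3]{Ked22}. The case $j=1$ therefore shows that every subisocrystal of $H^\dagger$ comes from a subconnection of $H$ over $\Qb_p$, and that non-isomorphic constituents remain non-isomorphic.

\subsection{The semisimple component}
We use the notation of Section \ref{subsec:mu} at the point $u_0=\pi$. Let $\Phi_p=\Psi(1)^{-1}\in\GL(H_\pi)$. Its \emph{Newton cocharacter} $\nu_p$ is the rational cocharacter defined by the decomposition according to the valuations of the eigenvalues.

\begin{thm}\label{thm:Newton}
For large $p$, we have $\Phi_p\in\cN$, so that $\nu_p$ factors through $\cN^0=G'Z$. Let $\gamma$ be the diagram automorphism induced by $\Phi_p$.
\begin{enumerate}
\item The dominant conjugate $\nu'_p$ of the $G'$-component of $\nu_p$ satisfies $\nu'_p=\mu_\gamma+O(1/p)$.
\item There is a number field $L$ such that, if $p$ splits completely in $L$, then $\gamma=1$ and $\Phi_p$ preserves each isotypic component of $H$.
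\item On an isotypic component preserved by $\Phi_p$, the sum of the slopes and the sum of the Hodge exponents differ by $O(1/p)$.
\end{enumerate}
\end{thm}

\begin{proof}
The reductive group $G\cdot\Gm$ is the fixer of its invariants in finitely many spaces $\End(H_\pi)^{\otimes j}$. By Proposition \ref{prop:tensors}, $\Phi_p$ preserves these spaces of invariants. Hence $\Phi_p\in\cN$. The cocharacter $\nu_p$ factors through the algebraic group generated by $\Phi_p$, hence through $\cN^0$.

We will use the following remark. A horizontal endomorphism $e$ of a tensor construction which commutes with $\Phi_p$ at $t=1$ is compatible with $\Psi$. Indeed $\Psi^{-1}e(\pi t^p)\Psi$ and $e(\pi t)$ are horizontal and agree at $t=1$.

(1) We first make choices independent of $p$. For each diagram automorphism $\gamma$, fix a finite set $X_\gamma$ of $\gamma$-invariant dominant elements of the root lattice which spans the $\gamma$-invariant rational weights. For $\chi\in X_\gamma$, the representation of highest weight $\chi$ extends to $\mathrm{Aut}(\fg)^0\rtimes\langle\gamma\rangle$. As $\fg$ is a faithful self-dual representation of this reductive group, the extension is a direct summand of some $\fg^{\otimes j}$. We fix an equivariant projector over $\Qb$. By Section \ref{subsec:mu}, it defines a direct summand $P_{\gamma,\chi}$ of the filtered connection $\End(H)^{\otimes j}$. This connection is irreducible, and its largest exponent is $\langle\chi,\mu\rangle$.

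Now let $\gamma$ be induced by $\Phi_p$ and let $\chi\in X_\gamma$. The projector commutes with $\Phi_p$, so $P_{\gamma,\chi}$ is controlled along the primes with this value of $\gamma$, by Theorem \ref{thm:Mazur}. Its largest slope is $\langle\chi,\nu'_p\rangle$. Proposition \ref{prop:trace} gives
\[
\langle\chi,\nu'_p\rangle=\langle\chi,\mu\rangle+O(1/p)=\langle\chi,\mu_\gamma\rangle+O(1/p).
\]
Since $\Phi_p$ commutes with $\nu_p$, the cocharacter $\nu'_p$ is $\gamma$-invariant. So is $\mu_\gamma$, and invariant cocharacters are determined by their pairings with $X_\gamma$. This proves (1).

(2) The finite group $\mathrm{Out}(\fg)$ acts faithfully on the $G'$-invariants of $\bigoplus_{1\leq j\leq j_0}\fg^{\otimes j}$, for a fixed $j_0\geq1$. Choose Galois stable $\ZZ_\ell$-lattices in models of $R_1,\dots,R_{j_0}$, and let $L$ trivialize their reductions modulo $\ell^2$. If $p$ splits completely in $L$, the eigenvalues of Frobenius on these representations are congruent to $1$ modulo $\ell^2$. None of them is thus a nontrivial root of unity. But $\Phi_p$ acts with finite order on the invariants above, through $\gamma$, and on the centre of $\End_G(H_\pi)$, by permuting the isotypic projectors. By Proposition \ref{prop:tensors}, both actions are trivial.

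(3) Such a component is controlled, and we take the determinant in Definition \ref{def:controlled}(3) at $t=1$.
\end{proof}

\subsection{The multiplicity spaces}
The following complement is not needed for Theorem \ref{thm:main}.

\begin{prop}\label{prop:classical}
Let $V$ be as in Section \ref{subsec:family} and fix $b\in B(\QQ)$. Assume that $p$ is large and splits completely in $L$, and that $\coH^w(Y_b)$ is ordinary at $p$. Then the slopes of $H(V)$ differ from its Hodge exponents by at most $C/p$.
\end{prop}

\begin{proof}
By (F3), horizontal endomorphisms of $V^\dagger$ are algebraic. So $\End_\nabla(V)$ is a Frobenius stable subalgebra of $\End\coH^w_{\mathrm{dR}}(Y_b)$, with the induced Hodge filtration. Each $\End(M_i)$ is a direct factor of this algebra by (H1). The projection onto it is compatible with the filtrations by (H2), and with Frobenius by \eqref{eq:Psi}.

By ordinarity, $F^\alpha\End(M_i)$ meets the part of slopes $<\alpha$ trivially, for every $\alpha$. The slopes and the Hodge exponents of $\End(M_i)$ both add up to zero, so these two subspaces are complementary. Intersecting the two filtrations gives an algebra grading which splits both. The slopes of $M_i$ are therefore the $h_{ij}$ up to a common shift. By Theorem \ref{thm:Newton}(3) this shift is $O(1/p)$, and we conclude by Theorem \ref{thm:Newton}(1) and (2).
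\end{proof}

\section{Proof of Theorem \ref{thm:main} and of its corollaries}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
For large $p$, the groups $\coH^n_c(U_{\Fb_p},\cL_{\psi(tf)})$ are the stalks of a lisse sheaf $\cF$ on $\Gm$, which comes from the Fourier transform of the perverse sheaf ${}^{\mathrm p}\mathcal H^nRf_!\Qb_\ell$. This perverse sheaf is tame for large $p$, and the total dimension of its vanishing cycles equals both $\rk\cF$ and $\rk H$. On a small open set $B\subset\Afu_\QQ$, it is $R^{n-1}f_!\Qb_\ell[1]$.

\emph{Step 1: reduction to smooth projective families.} After shrinking $B$, there are direct sums $\cV^\pm$ of sheaves $R^wg_*\Qb_\ell$, with $g$ smooth and projective, such that
\begin{equation}\label{eq:K}
[R^{n-1}f_!\Qb_\ell]=[\cV^+]-[\cV^-]
\end{equation}
in the Grothendieck group of lisse sheaves on $B$, modulo geometrically constant sheaves. This is clear if $f$ is proper. In the other case, the sheaves $R^qf_!\Qb_\ell$ with $q\neq n-1$ are geometrically constant on $B$ by (H1). By resolution of singularities, the class of the generic fibre of $f$ in the Grothendieck group of varieties over $\QQ(\theta)$ is a combination of smooth projective varieties. Spreading out gives \eqref{eq:K}. The same identity holds for mixed Hodge modules, and modulo large primes.

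Let $V^\pm$ be the de Rham realizations of $\cV^\pm$. Extending \eqref{eq:K} to $\Afu$ only adds punctual terms, whose Fourier transforms have geometric constituents of rank one. Let $\sharp$ denote the sum of the Jordan--H\"older factors whose geometric constituents have rank greater than one. We obtain
\begin{equation}\label{eq:sharp}
\cF^\sharp\oplus\cF(V^-)^\sharp\simeq\cF(V^+)^\sharp,\qquad H^\sharp\oplus H(V^-)^\sharp\simeq H(V^+)^\sharp.
\end{equation}
The second identity is compatible with the Hodge exponents of the isotypic components.

\emph{Step 2: the slopes.} On a curve, algebraic lisse sheaves have crystalline companions, which are unique up to semisimplification (\cite[\S4.4 and Prop.\,A.4.1]{Abe18}, see also \cite{Ked22}). Passing to companions commutes with $\sharp$, since the discarded factors are those which become sums of rank one objects over a finite extension of $\FF_p$. Let $\mathcal E$ be the semisimple companion of $\cF^\sharp$. By \eqref{eq:sharp} and Proposition \ref{prop:companion}, it is a sum of Frobenius stable subquotients of $H(V^+\oplus V^-)^\dagger$. These are algebraic, by the remark following Proposition \ref{prop:tensors}. Comparing multiplicities in \eqref{eq:sharp} shows that the connection underlying $\mathcal E$ is $(H^\sharp)^\dagger$.

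We apply Theorem \ref{thm:Newton} to $V^+\oplus V^-$. Up to isogeny, the group $G'$ of $H^{\mathrm{ss}}$ is the image, in the automorphisms of the fibre $\mathcal E_1$, of the corresponding group for $V^+\oplus V^-$. The Hodge cocharacters correspond by Section \ref{subsec:mu}. Frobenius normalizes this image, so it induces a diagram automorphism $\gamma_p$ which preserves the class of the representation. By Theorem \ref{thm:Newton}(1), the slopes of $\mathcal E_1$ are
\[
\langle\chi,\mu_{\gamma_p}\rangle+s_{ij}(p)+O(1/p),
\]
where the $s_{ij}(p)$ are the weights of the $Z$-component of $\nu_p$ on the multiplicity space of $P_i$. When $P_i$ has rank one its only weight is $\chi=0$, and we take for the corresponding $s_{ij}(p)$ the remaining slopes of $\cF_1$. Their number is correct, since $\rk\cF=\rk H$.

\emph{Step 3: the last two assertions.} The first is Theorem \ref{thm:Newton}(2). Let $\rk P_i>1$. Frobenius preserves the $P_i$-isotypic components of $H(V^\pm)$ if $p$ splits completely in $L$. It also does so if $m=1$, because $P_i$ is then the only constituent of the $F$-isocrystal $\mathcal E$. We apply Theorem \ref{thm:Newton}(3) to $V^+$ and $V^-$ and subtract. The weights of $G'$ on $P_i$ add up to zero, so $\sum_js_{ij}(p)=\sum_jh_{ij}+O(1/p)$. Modifying the $s_{ij}(p)$ by $O(1/p)$ gives equality.\qed

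\medskip
Corollary \ref{cor:ordinary} follows at once: in both cases $\gamma_p=1$ and $s_{i1}(p)=h_{i1}$.

\begin{remark}\label{rem:sign}
Suppose that a finite group $\Gamma$ acts on $(U,f)$, and let $\varepsilon$ be a character of order two. If the $\varepsilon$-part of the twisted cohomology lives in degree $n$, then Theorem \ref{thm:main} and Corollary \ref{cor:ordinary} hold for this part. In Step 1 one uses the class $[U/\ker\varepsilon]-[U/\Gamma]$, and the rest of the proof is unchanged.
\end{remark}

\subsection{Proof of Corollary \ref{cor:Airy}}
Let $U_a\subset\mathbb A^k$ be the hyperplane $\sum x_i=a$, and let $f=\frac13\sum x_i^3$. By the K\"unneth formula and summation over $z$, the group in the corollary is the sign part of $\coH^{k-1}_c(U_{a,\Fb_p},\cL_{\psi(f)})(-1)$ for the action of the symmetric group. Rescaling the variables replaces $(U_a,f)$ with $(U_1,a^3f)$, which only changes $\psi$. As $k$ is odd, the leading form of $f$ on $U_1$ is nonsingular, so the twisted cohomology lives in degree $k-1$. We let $H$ be the sign part of the connection of $(U_1,f)$ and use Remark \ref{rem:sign}.

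We first find the Hodge exponents. On $U_1$ or $U_0$, a top form of degree $\leq e$, differentials included, has its class in $F^{k-1-e/3}$ \cite{Yu14}. The graded space of the degree filtration is the Jacobian module of the leading form. This filtration and the irregular Hodge filtration are both symmetric about $(k-1)/2$, so they coincide. Hence the sign parts for $U_1$ and $U_0$ have the same Hodge exponents. After the Tate twist, the one for $U_0$ is $\coH^1_{\mathrm{dR}}(\Afu,\Sym^k\Ai)$. By \cite[Th.\,1.1]{SY23}, its exponents are $(k+2i)/3$ for $1\leq i\leq r=(k+1)/2$.

It remains to show that $G'=\mathrm{SL}_r$. The pullback of $H$ by $u=a^3$ is the restriction to $\Gm$ of the Fourier transform of $\Sym^k\Ai$, which is irreducible \cite[\S6.2]{SY23}. So $\fg$ acts irreducibly, by Lemma \ref{lem:groups}.

The critical points of $f$ on $U_1$ are nondegenerate. They form $r$ orbits, given by $x_i=\pm1/l$ with $l=1,3,\dots,k$, and the critical values are $1/(3l^2)$. Each orbit contributes at most one dimension to the sign part, hence exactly one. The exponential torus at infinity thus provides a diagonal element $\diag(c_1,\dots,c_r)=\diag(1,1/9,\dots,1/k^2)$ of $\mathrm{Lie}\,G$.

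By Gabber's torus trick \cite[Th.\,1.0]{Kat90}, $\fg$ contains every traceless diagonal matrix whose entries satisfy all the relations $c_i+c_j=c_{i'}+c_{j'}$ which hold among the $c_i$. Since $c_i\leq1/9$ for $i>1$, the index $1$ occurs equally often on both sides of such a relation. So $\fg$ contains $\diag(r-1,-1,\dots,-1)$. By Kostant's theorem \cite[Th.\,1.1]{Kat90}, an irreducible semisimple Lie algebra containing this matrix is $\mathfrak{sl}_r$. Corollary \ref{cor:ordinary}(2) now applies.\qed

\end{document}
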